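\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{example}{Example}[section]

\def\O{{\mathcal O}}
\def\L{{\mathcal L}}
\def\RR{{\mathcal R}}
\def\XX{{\mathcal X}}
\def\B{{\mathbb B}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\reg{{\mathrm{reg}}}
\DeclareMathOperator{\Alb}{Alb}

\begin{document}

\title[Mirrors and the Miyaoka-Yau bound]{Arrangements of mirrors and simply connected varieties near the Miyaoka-Yau bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Miyaoka-Yau inequality is asymptotically sharp for simply connected varieties in every dimension. Given $n\geq 2$ and the fundamental group of any nonsingular projective variety, we construct nonsingular $n$-folds with that group, with ample canonical class, and with all Chern ratios arbitrarily close to those of a ball quotient. The Chern slopes of $n$-folds with this group and ample canonical class are dense in $[\frac12,2+\frac2n]$. The examples are complete intersections built from a Picard modular variety and its Albanese map. Their fundamental group is controlled by the connectedness of an arithmetic arrangement of hyperplanes in the ball.
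\end{abstract}

\maketitle

\section{Introduction.} \label{s1}

Let $V$ be a nonsingular complex projective variety of dimension $n\geq 2$ with ample canonical class. Each partition $I=(i_1,\ldots,i_r)$ of $n$ gives a Chern number $c_I(V)=c_{i_1}(V)\cdots c_{i_r}(V)$. The quotients $c_I(V)/c_1^n(V)$ are the \underline{Chern ratios} of $V$, and
$$\sigma(V):=\frac{c_1^n(V)}{c_1^{n-2}c_2(V)}$$
is its \underline{Chern slope}. The Miyaoka-Yau inequality \cite{Yau} says that $0<\sigma(V)\leq 2+\frac2n$, and the upper bound is attained exactly by the quotients of the ball $\B^n$. These have the same Chern ratios as $\P^n$, and infinite fundamental group. One would like to know whether a better inequality holds when $V$ is simply connected. We show that there is none, in any dimension and for any fixed fundamental group.

\vspace{0.2cm}
\textbf{Theorem \ref{main}.} Let $n\geq 2$, and let $T$ be a nonsingular projective variety. There are nonsingular projective $n$-folds $V$ with $K_V$ ample and $\pi_1(V)\simeq\pi_1(T)$ whose Chern ratios are all arbitrarily close to those of a compact ball quotient. In particular, there are \textbf{simply connected} ones with $\sigma(V)$ arbitrarily close to $2+\frac2n$.

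\vspace{0.2cm}
\textbf{Theorem \ref{dense}.} For $n$ and $T$ as above, the Chern slopes of nonsingular projective $n$-folds $V$ with $K_V$ ample and $\pi_1(V)\simeq\pi_1(T)$ are dense in $[\frac12,2+\frac2n]$.
\vspace{0.2cm}

For surfaces the problem has a long history. Persson, Peters and Xiao \cite{PPX} found simply connected surfaces with slopes up to $2.\overline{703}$. Urz\'ua \cite{U} reached $\frac{71}{26}$ by showing that log Chern ratios of arrangements of curves are limits of Chern ratios, and Roulleau and Urz\'ua \cite{RU} reached $3$ with an arrangement of elliptic curves. Troncoso and Urz\'ua \cite{TU} obtained density in $[1,3]$ for minimal surfaces with a prescribed group, and conjectured the same with ample canonical class. Falla Luza \cite{FL} enlarged the interval to $[\frac12,3]$, with ample canonical class on $[\frac12,2]$. The case $n=2$ of Theorem \ref{dense} contains that conjecture.

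The geography of threefolds was begun by Hunt \cite{Hunt}, and Torres-Nova \cite{TN} has carried the root covers of \cite{U} to dimension three, where their singularities are a serious obstacle. We have not found in the literature any simply connected varieties of dimension $n\geq 3$ that approach the Miyaoka-Yau bound. In Hunt's coordinates $[c_1^3:c_1c_2:c_3]$, our threefolds tend to $[16:6:1]$.

We keep from \cite{U} the idea of approximating the log Chern ratios of an open variety, which for us is a ball quotient. The proof has two independent parts. The first removes the fundamental group of a variety while almost preserving its Chern ratios.

\vspace{0.2cm}
\textbf{Theorem \ref{transfer}.} Let $X$ be a \textbf{reflective} variety of dimension $n\geq 2$ (see Definition \ref{refl}). Then the Chern ratios of $X$ are limits of Chern ratios of nonsingular projective $n$-folds with ample canonical class and fundamental group $\pi_1(T)$.
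\vspace{0.2cm}

A reflective variety comes with a finite group $G$. We blow up finitely many points of a quotient $(X\times A)/G$, where $A$ is an abelian variety, and take complete intersections in the result. The linear system is moved by the powers of a \textbf{shear} of $\Alb(X)\times A$. This does not affect the Lefschetz theorem, and in the limit only $X$ contributes to the Chern ratios. The factor $T$ is introduced as in Catanese \cite{Cat} and Troncoso-Urz\'ua \cite{TU}.

The second part provides reflective varieties close to the bound. They are toroidal compactifications of Picard modular varieties over $\Q(\sqrt{-7})$. We need the modular group to be generated by reflections in every dimension (Corollary \ref{gen}). In dimension two this is due to Mark, Paupert and Polletta \cite{MPP}, who ask whether such lattices exist in all dimensions; see also Allcock \cite{All}. We deduce it from the connectedness of the \textbf{arrangement of mirrors}. In dimension three connectedness follows from a positive self-intersection number, in the spirit of Nori \cite{Nori}. We then go up in dimension by means of Kneser's neighbouring lattices \cite{Kn}.

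\vspace{0.1cm}
We work over $\C$, and varieties are irreducible. The nonsingular locus of $M$ is $M_{\reg}$. When no confusion is possible, a divisor class and its pull-backs have the same name. The letter $T$ always denotes a nonsingular projective variety, possibly a point.

\tableofcontents

\section{Linear sections and reflective varieties.} \label{s2}

We will use the following form of the Lefschetz theorem.

\begin{thm}[Goresky-MacPherson] \label{GM}
Let $U$ be a nonsingular quasi-projective variety of dimension $d$. Let $\phi:U\to\P^N$ be generically finite onto its image, with all fibers of dimension at most $f$, where $f\geq1$. Let $\Lambda$ be a linear subspace of codimension $c\geq 1$. Assume that $\Lambda$ is general or that $U$ is projective. Then $\pi_i(\phi^{-1}\Lambda)\to\pi_i(U)$ is bijective for $i\leq d-c-f$, and onto for $i=d-c-f+1$.
\end{thm}

\begin{proof}
Let $\delta_k$ be the dimension of the set of points outside $\Lambda$ with $k$-dimensional fiber. By \cite[Part II, Thm. 1.1]{GM}, the map is bijective for $i<\hat n$ and onto for $i=\hat n$, where
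$$\hat n=d-1-\sup_k\big(2k+\delta_k-d+\min(\delta_k,c-1)\big).$$
For $k\geq1$ we have $k+\delta_k\leq d-1$, and so $\hat n\geq d-c-f+1$.
\end{proof}

Let $X$ be a nonsingular projective variety, with universal cover $\widetilde X$ and Albanese map $\alpha:X\to\Alb(X)$. A point $x\in X$ is \underline{good} if the differential of $\alpha$ is injective at every point of $\alpha^{-1}(\alpha(x))$. For a finite group $G$ of automorphisms of $X$, let $\Pi(X,G)$ be the group of all lifts to $\widetilde X$ of the elements of $G$. It is an extension of $G$ by $\pi_1(X)$.

\begin{defi} \label{refl}
The variety $X$ is \underline{reflective} if $K_X$ is ample and, for some $G$, the group $\Pi(X,G)$ is generated by elements $\tilde s_1,\ldots,\tilde s_r$ of order two ($r\geq1$), each of which fixes a point of $\widetilde X$ lying over a good point.
\end{defi}

For a reflective $X$, the map $\alpha$ is generically finite onto its image, and
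\begin{equation} \label{noinv}
H^1(X,\Q)^G=H^1(\Pi(X,G),\Q)=0.
\end{equation}

\begin{example} \label{prod}
A hyperelliptic curve is reflective, with $G$ generated by the hyperelliptic involution. A product of reflective varieties is reflective, with the product of the groups.
\end{example}

\section{Sheared complete intersections.} \label{s3}

Let $X$ be reflective of dimension $n\geq2$. Write $s_i\in G$ for the image of $\tilde s_i$, and $x_i\in X$ for the corresponding good point. Each $s_i$ has order two, because $\pi_1(X)$ acts freely on $\widetilde X$. The group $G$ acts on $\Alb(X)$ by affine maps so that $\alpha$ is equivariant. Let $B$ be the group of translations of $\Alb(X)$, with the induced linear action.

Fix an integer $k>n$ and an elliptic curve $E$. We define the abelian varieties
$$P:=\Big\{a:G\to E^k \ \Big|\ \sum_{g\in G}a(g)=0\Big\} \ \ \ \text{and} \ \ \ A:=B\times P,$$
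where $G$ acts on $P$ by translating the argument. The fixed locus in $P$ of any $g\neq1$ has codimension at least $k$. By \eqref{noinv}, we have $H^1(A,\Q)^G=0$. We choose $a_i\in P$ with stabilizer exactly $\langle s_i\rangle$, for instance a function whose level sets are the cosets of $\langle s_i\rangle$.

The map $\alpha$ induces a morphism from $W:=(X\times A)/G$ to $W_0:=(\Alb(X)\times A)/G$. Let $\mathcal I$ be the ideal of the finite subset of $W_0$ given by the points $(\alpha(x_i),0,a_i)$. Let $M_0$ be the blow-up of $W_0$ along $\mathcal I$, and let $\beta:M\to W$ be the blow-up along $\mathcal I\O_W$. We obtain a morphism $M\to M_0$, and $M$ is closed in $W\times_{W_0}M_0$. We denote by $F$ the exceptional Cartier divisor of $M_0$, and also its pull-back to $M$.

\begin{prop} \label{ambient}
The variety $M$ has only quotient singularities, and
\begin{itemize}
\item[1.] its singular locus has codimension at least $k$;
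\item[2.] $K_M=\beta^*K_W+R$, where $R$ is an effective $\Q$-divisor supported on $F$;
\item[3.] the group $\pi_1(M_{\reg})$ is finite.
\end{itemize}
\end{prop}

\begin{proof}
Away from $F$, the assertions on singularities follow from the choice of $P$. Near $(\alpha(x_i),0,a_i)$, take coordinates on which $s_i$ acts by $\pm1$. Then $\mathcal I$ is generated by the invariant coordinates and the products of two anti-invariant ones.

The points of $W$ over this point are the images of the points $y=(x,0,a_i)$ with $\alpha(x)=\alpha(x_i)$. Since $x_i$ is good, there are finitely many, and near each $y$ the variety $X\times A$ embeds in $\Alb(X)\times A$. The tangent space at $y$ contains that of $P$, so it meets the $(-1)$-eigenspace of $s_i$ in dimension $b\geq k$. Hence there are coordinates $u_1,\ldots,u_a,t_1,\ldots,t_b$ at $y$ such that $\mathcal I\O_W$ is generated by the $u_j$ and the $t_jt_l$, and one of the following holds:
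\begin{itemize}
\item[(i)] $y$ has trivial stabilizer, and $W$ is locally $\C^{a+b}$;
\item[(ii)] $y$ has stabilizer $\langle s_i\rangle$, and $W$ is locally the quotient of $\C^{a+b}$ by $t\mapsto-t$.
\end{itemize}

The blow-up is covered by the charts where some $t_j^2$ or some $u_j$ generates the ideal. The chart of $t_1^2$ is nonsingular. Its coordinates are the $t_j/t_1$ with $j>1$, the $u_j/t_1^2$, and one more, which is $t_1$ in case (i) and $t_1^2$ in case (ii). For the chart of $u_1$, put $z=\sqrt{u_1}$. This chart is the product of a nonsingular factor with the quotient by $\pm1$ of the space with coordinates $(z,t_1/z,\ldots,t_b/z)$ in case (i), and $(t_1/z,\ldots,t_b/z)$ in case (ii). This proves part 1. The exceptional locus over $y$ is irreducible, and in the first chart its discrepancy is seen to be $2a+b-1$ in case (i) and $\frac12(2a+b-2)$ in case (ii). This proves part 2.

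Let $W^\circ\subset W$ be the image of the locus where $G$ acts freely, minus the blown-up points. Only a set of codimension at least two has been removed from $X\times A$, and so
$$\pi_1(W^\circ)=H_1(A,\Z)\rtimes\Pi(X,G).$$
This group maps onto $\pi_1(M_{\reg})$. The point $y=(x_i,0,a_i)$ is of type (ii). A small loop around $\{t_1^2=0\}$ is trivial in $M_{\reg}$, and it lifts to a path from $(u,t)$ to $(u,-t)$ near $y$. Thus the kernel contains an element lying over $\tilde s_i$, for every $i$. It follows that $\pi_1(M_{\reg})$ is generated by the image of $H_1(A,\Z)$. In particular it is abelian, and so it is a quotient of the coinvariants $H_1(A,\Z)_G$. These are finite because $H^1(A,\Q)^G=0$.
\end{proof}

\begin{defi}
The \underline{shear} is the automorphism $(z,b,a)\mapsto(z-b,b,a)$ of $\Alb(X)\times B\times P$.
\end{defi}

The shear commutes with $G$ and fixes each $(\alpha(x_i),0,a_i)$. Therefore it induces an automorphism of $M_0$ preserving $F$. For $m\geq0$, let
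$$\Phi_m:M\times T\to M_0\times T$$
be the natural map followed by the $m$-th power of the shear. It is generically finite onto its image. Its fibers have dimension at most $n-1$, as those of $\alpha$ do.

Take ample divisors $\theta$ on $\Alb(X)/G$ and $\eta$ on $(A/G)\times T$. For small rational $\nu>0$, the class $H:=\theta+\eta-\nu F$ is ample on $M_0\times T$. We rescale it to be very ample, and we set
$$H_m:=\Phi_m^*H \ \ \ \text{and} \ \ \ c:=\dim A+\dim T\geq k.$$
The \underline{sheared complete intersection} $V_m\subset M\times T$ is the preimage under $\Phi_m$ of the intersection of $c$ general members of $|H|$.

\begin{prop} \label{Vm}
After replacing $H$ by a multiple independent of $m$, every $V_m$ is a nonsingular projective variety of dimension $n$, and
\begin{itemize}
\item[1.] $\pi_1(V_m)\simeq\pi_1(M_{\reg})\times\pi_1(T)$;
\item[2.] on $V_m$, the divisor $H_m$ is base point free and big, and $K_{V_m}-(c-1)H_m$ is ample.
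\end{itemize}
\end{prop}

\begin{proof}
We have $\dim (M\times T)=n+c$. Since $k>n$, the set $V_m$ misses the singular locus, and it is nonsingular by Bertini's theorem. Theorem \ref{GM}, with $U=M_{\reg}\times T$ and $f=n-1$, gives connectedness and part 1. Bigness of $H_m$ on $V_m$ follows from $H_m^{n+c}>0$.

By adjunction, it remains to make $K_{M\times T}+H_m$ ample for all $m$. Write it as
$$\big(\beta^*K_W+\tfrac13H_m\big)+\big(R+\tfrac13H_m\big)+\big(K_T+\tfrac13H_m\big).$$
The class $K_W$ pulls back to $K_X$ on $X\times A$, so it comes from an ample class on $X/G$. The map $M\times T\to (X/G)\times M_0\times T$ defined by the projection and $\Phi_m$ is finite. Hence the first summand is ample.

The second summand is nonnegative on curves not contained in $F\times T$. On $F\times T$ the class $H_m$ is ample and does not depend on $m$, because $\theta$ is trivial there. Thus one multiple of $H$ makes the second summand nef for all $m$. The third is $\Phi_m^*(K_T+\frac13H)$, which is also nef for a large multiple of $H$.
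\end{proof}

\section{Numerical invariants of sheared complete intersections.} \label{s4}

We keep the notation of Section \ref{s3}, and put $q:=\dim B$.

\begin{prop} \label{chern}
There is a constant $\kappa>0$ such that, for every partition $I$ of $n$,
$$c_I(V_m)=\kappa\, m^{2q}\,c_I(X)+O(m^{2q-1}).$$
\end{prop}

\begin{proof}
Let $M'\to M$ be a resolution which is an isomorphism over $M_{\reg}$. Then $V_m$ is a complete intersection in $M'\times T$, with total Chern class $c(M'\times T)(1+H_m)^{-c}$. So there are classes $\gamma_j$ of codimension $n-j$, independent of $m$, such that
\begin{equation} \label{adj}
c_I(V_m)=\sum_{j=0}^n\gamma_j\cdot H_m^{c+j}, \ \ \ \ \gamma_0=c_I(M'\times T).
\end{equation}
Resolve the rational map $X\times A\dashrightarrow M'$ by a birational morphism $Z\to X\times A$ which is an isomorphism over the preimage of $W^\circ$. We evaluate \eqref{adj} on $Z\times T$, which multiplies it by $|G|$.

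Identify $\Alb(X)$ with $B$, and let $p:Z\times T\to B$ be the projection to the first factor of $A$. In cohomology,
$$H_m=\psi_m^*\theta+\eta-\nu F, \ \ \ \text{where} \ \ \psi_m=\alpha-mp.$$
On $H^1(B,\Q)$ we have $\psi_m^*=\alpha^*-mp^*$, and $H^1$ generates the cohomology of $B$. Thus $\psi_m^*\theta^l$ is a polynomial in $m$ of degree at most $2l$. It vanishes for $l>q$, and for $l=q$ its coefficient of $m^{2q}$ is $p^*\theta^q$. This class is a positive multiple of a general fiber of $p$. As $F$ lies over $0\in B$, we get $p^*\theta^q\cdot F=0$.

Therefore $H_m^{c+j}$ is a polynomial in $m$ of degree at most $2q$, whose coefficient of $m^{2q}$ is
$$\binom{c+j}{q}\,p^*\theta^q\cdot\eta^{c+j-q}.$$
This comes from $A\times T$, which has dimension $c$. It is zero for $j>0$. For $j=0$ it is a positive multiple of the class of a general fiber of $Z\times T\to A\times T$. Such a fiber is a copy of $X$ with trivial normal bundle, along which $Z\times T\to M'\times T$ is \'etale. Hence $\gamma_0$ has degree $c_I(X)$ on it.
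\end{proof}

\begin{thm} \label{transfer}
Let $X$ be a reflective variety of dimension $n\geq2$. There are nonsingular projective $n$-folds $V$ with $K_V$ ample and $\pi_1(V)\simeq\pi_1(T)$ whose Chern ratios are all arbitrarily close to those of $X$. Given $\ell>0$, we may also require that $V$ has a big and base point free divisor $H$ with $K_V-\ell H$ ample.
\end{thm}

\begin{proof}
Take $k>\max(n,\ell+1)$, and let $V$ be the cover of $V_m$ corresponding to the subgroup $\pi_1(T)$. It is a finite \'etale cover by Propositions \ref{ambient} and \ref{Vm}. So it inherits part 2 of Proposition \ref{Vm}, and it has the Chern ratios of $V_m$. Now let $m$ tend to infinity in Proposition \ref{chern}.
\end{proof}

\section{The arrangement of mirrors in $\B^n$.} \label{s5}

Let $\tau=\frac{1+\sqrt{-7}}2$ and $\O=\Z[\tau]$. This ring is a principal ideal domain with units $\pm1$, in which $2=\tau\bar\tau$ splits. Lattices will be Hermitian $\O$-lattices. Let $L_n$ be the lattice with orthogonal basis $e_0,\ldots,e_n$ and norm $-|z_0|^2+|z_1|^2+\cdots+|z_n|^2$. Let $\Gamma_n$ be its unitary group, $P\Gamma_n=\Gamma_n/\{\pm1\}$, and $\Gamma_n(N)$ the kernel of reduction modulo $N$. The ball $\B^n$ is the set of negative lines in $L_n\otimes_{\O}\C$.

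\begin{defi}
The \underline{mirror} of a vector $v\in L_n$ of positive norm is the set of negative lines in $v^\perp$. A \underline{reflection} is an element of $\Gamma_n$ which is $-1$ on such a $v$ and the identity on $v^\perp$. A \underline{root} is a vector of norm $1$. For a lattice $L$, the \underline{root graph} $\RR(L)$ has the roots of $L$ as vertices and the orthogonal pairs as edges.
\end{defi}

The mirrors of two roots $u\neq\pm v$ meet exactly when $|\langle u,v\rangle|<1$, that is, when $u\perp v$. The facts we need about lattices are in the Appendix. In particular, the orthogonal complement of a root of $L_n$ is isomorphic to $L_{n-1}$ (Corollary \ref{unimod}).

A \underline{level} is a normal subgroup $\Gamma$ of finite index in $\Gamma_n$ which is contained in $\Gamma_n(4)$. We recall the standard facts on $X_\Gamma^\circ=\B^n/\Gamma$ (see \cite{AMRT,Mok,Mum}). It has a nonsingular projective toroidal compactification $X_\Gamma$, on which $\Gamma_n$ acts. The boundary $\Delta$ is a disjoint union of abelian varieties with negative normal bundles, which are contracted to points in the Baily-Borel compactification. The tautological line bundle of $\B^n$ extends to a class $\L$ with
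$$K_{X_\Gamma}+\Delta=(n+1)\L,$$
and $\L$ is the pull-back of an ample class on the Baily-Borel compactification. It restricts to the corresponding class on the quotient of a mirror. By Hirzebruch-Mumford proportionality, the log Chern numbers are
\begin{equation} \label{HM}
\bar c_I(X_\Gamma,\Delta)=c_I(\P^n)\,(-\L)^n.
\end{equation}

\begin{prop} \label{base}
If $L\subseteq L_3$ is a sublattice of index at most $2$, then $\RR(L)$ is connected.
\end{prop}

\begin{proof}
The group $\Gamma=\Gamma_3(4)$ preserves $L$. Let $D=\sum D_i$ be the image in $X_\Gamma^\circ$ of the mirrors of the roots of $L$. Roots which are congruent modulo $4$ are not orthogonal. Hence $D$ has simple normal crossings, and each $D_i$ is isomorphic to $\B^2/\Gamma_2(4)$.

Embed the Baily-Borel compactification by a multiple $j\L$, and let $S$ be a general hyperplane section. It is a nonsingular projective surface contained in $X_\Gamma^\circ$, and $\pi_1(S)\simeq\Gamma$ by Theorem \ref{GM}. Put $C_i=D_i\cap S$, which is an irreducible curve, and $C=\sum C_i$.

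We compute $C\cdot C_i$ on the compactification of $D_i$, where $C_i$ has class $j\L$. By adjunction, the normal bundle of $D_i$ has class $3\L-4\L=-\L$. Suppose that $D_i$ comes from the root $v$. The other components of $D$ cut on $D_i$ the mirror curves of the roots of $L\cap v^\perp$, which is a sublattice of index at most $2$ in $v^\perp\simeq L_2$. By Lemma \ref{vol}, their total degree with respect to $\L$ is at least $\frac32\L^2$. Therefore
$$C\cdot C_i\geq j\big(-1+\tfrac32\big)\L^2>0 \ \ \ \text{for all } i.$$

Thus $C$ has ample normal bundle in $S$. A multiple of $C$ is then base point free \cite[Example 1.2.30]{Laz}, and it defines a generically finite morphism. By Theorem \ref{GM}, $C$ is connected and $\pi_1(C)\to\Gamma$ is onto. So the preimage of $C$ in $\B^3$ is connected. It meets the mirror of every root of $L$, and hence the union of these mirrors is connected. The proposition follows, since $v$ and $-v$ have the same neighbours.
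\end{proof}

\begin{thm} \label{conn}
Let $n\geq3$. If $L\subseteq L_n$ is a sublattice of index at most $2$, then $\RR(L)$ is connected.
\end{thm}

\begin{proof}
By Proposition \ref{base}, we may take $n\geq4$ and assume the statement for $n-1$.

\vspace{0.1cm}
\textbf{(1)} \emph{If $L\subset L_n$ has index $2$, then $\pi_0\RR(L)\to\pi_0\RR(L_n)$ is bijective.}

Let $v$ be a root of $L_n$. By induction, $\RR(L\cap v^\perp)$ is nonempty and connected, so it lies in one component $\lambda(v)$ of $\RR(L)$. If $u\perp v$ are roots, then $L\cap u^\perp\cap v^\perp$ contains a root by Corollary \ref{unimod}, and so $\lambda(u)=\lambda(v)$. Thus $\lambda$ is defined on $\pi_0\RR(L_n)$. Clearly $\lambda(v)$ lies in the component of $v$, and it contains $v$ when $v\in L$. Hence $\lambda$ is the inverse map. It is now enough to treat $L=L_n$.

\vspace{0.1cm}
\textbf{(2)} \emph{Neighbouring lattices.}

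Let $\XX$ be the set of unimodular lattices $N$ with $N[\frac12]=L_n[\frac12]$. All of them are isomorphic to $L_n$. Since $2$ splits, we have $L_n\otimes_{\Z}\Q_2=U\oplus U^*$, where $U\simeq\Q_2^{n+1}$ is the completion at $\tau$ and the form gives the duality. The lattices $N\in\XX$ correspond bijectively to the $\Z_2$-lattices $\Lambda\subset U$, through $N\otimes_{\Z}\Z_2=\Lambda\oplus\Lambda^*$.

Join $N$ to $N'$ by an edge when $\Lambda'\subset\Lambda$ has index $2$. For any two distinct sublattices $\Lambda',\Lambda''$ of index $2$ in $\Lambda$, fill in the square $\Lambda,\Lambda',\Lambda'\cap\Lambda'',\Lambda''$. The resulting complex is connected, and it is also simply connected. Indeed, the induction which proves the Jordan-H\"older theorem shows that two descending paths with the same ends are homotopic through squares. Given a closed path, choose a lattice contained in all its vertices, and join each vertex to it by a descending path. This cuts the closed path into pairs of descending paths with the same ends.

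\vspace{0.1cm}
\textbf{(3)} \emph{The sets $\pi_0\RR(N)$, for $N\in\XX$, are canonically identified.}

If $N$ and $N'$ are joined by an edge, then $N\cap N'$ has index $2$ in both. By (1) we get a bijection $\pi_0\RR(N)\simeq\pi_0\RR(N')$, which matches the two components containing any common root.

We claim that going around a square gives the identity. Let $N$ correspond to its largest lattice $\Lambda$, and let $u$ be a root of $N$. The image of $u^\perp$ in $N/\tau N=\Lambda/2\Lambda$ has dimension $n$, and the image of $\Lambda'\cap\Lambda''$ has codimension $2$. So they share a nonzero vector. By Corollary \ref{unimod}, this vector is the class of a root $v\perp u$. Then $v$ belongs to all four lattices of the square, and so the component of $u$ is carried to itself. The claim holds, and by (2) every $\pi_0\RR(N)$ is identified with $\pi_0\RR(L_n)$.

\vspace{0.1cm}
\textbf{(4)} \emph{Conclusion.}

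Let $v$ be a root of $L_n[\frac12]$, with components $(v',v'')\in U\oplus U^*$. The lattices $N\in\XX$ containing $v$ are those for which $\Lambda$ is the sum of $\Z_2v'$ and a lattice in $\ker v''$. They form a nonempty connected subgraph of $\XX$. By (3), $v$ therefore has a well defined class $[v]\in\pi_0\RR(L_n)$. Two orthogonal roots of $L_n[\frac12]$ lie in a common $N\in\XX$, and so they have the same class.

Finally, let $u\neq\pm v$ be roots of $L_n$. The lattice $u^\perp\cap v^\perp$ is primitive of corank one in the unimodular lattice $u^\perp$. Its Gram matrix is obtained from an invertible $n\times n$ matrix by deleting a row and a column, so it has rank at least $n-2\geq2$ modulo every prime ideal. We apply Lemma \ref{roots} to a complement of its radical, which has at most one negative direction. We obtain a root $w\in L_n[\frac12]$ orthogonal to $u$ and $v$. Hence $[u]=[w]=[v]$.
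\end{proof}

\begin{cor} \label{gen}
For every $n\geq2$, the group $P\Gamma_n$ is generated by finitely many reflections.
\end{cor}

\begin{proof}
These groups are finitely generated. By \cite[Thm. 1]{MPP}, $P\Gamma_2$ is generated by complex reflections. They have order two, because the units of $\O$ are $\pm1$.

Let $n\geq3$. The stabilizer of the vertex $e_n$ of $\RR(L_n)$ is $\Gamma_{n-1}$, which is transitive on the neighbours of $e_n$. The reflection in $e_n-e_{n-1}$ exchanges $e_n$ with one of its neighbours. As the graph is connected, $\Gamma_{n-1}$ and this reflection generate $\Gamma_n$. We conclude by induction, noting that $-1\in\Gamma_{n-1}$ and the reflection in $e_n$ have the same image in $P\Gamma_n$.
\end{proof}

\section{Projective varieties vs. log ball quotients.} \label{s6}

Let $n\geq2$. By Shimura \cite[Thm. 8.1]{Sh}, some level $\Gamma$ has positive first Betti number. Loops around $\Delta$ are torsion in homology, so $X_\Gamma$ has a nonzero holomorphic $1$-form. Let $\Omega_\Gamma$ be the space of $1$-forms on $\B^n$ coming from holomorphic forms on $X_\Gamma$. These spaces grow as $\Gamma$ shrinks, and we denote their union by $\Omega$. The next lemma is due to Eyssidieux \cite{Ey}. We recall the argument.

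\begin{lem} \label{imm}
For every sufficiently small level $\Gamma$, the Albanese map of $X_\Gamma$ has injective differential on $X_\Gamma^\circ$.
\end{lem}

\begin{proof}
The rational unitary group of $L_n$ commensurates $\Gamma_n$, and so it preserves $\Omega$. This group is dense in $U(n,1)$. The set of points $z$ where the values of $\Omega$ span a subspace of $T_z^*\B^n$ of maximal dimension is open and invariant, hence equal to $\B^n$. These subspaces form a nonzero subbundle, which is $U(n,1)$-invariant by continuity. The isotropy representation is irreducible, so $\Omega$ spans every cotangent space.

The locus where $\Omega_\Gamma$ fails to span is $\Gamma_n$-invariant, and it defines a Zariski closed subset of $\B^n/\Gamma_n(4)$. These subsets decrease with $\Gamma$ and have empty intersection. Thus one of them is empty.
\end{proof}

\begin{prop} \label{ballrefl}
If $\Gamma$ is a sufficiently small level and $K_{X_\Gamma}$ is ample, then $X_\Gamma$ is reflective.
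\end{prop}

\begin{proof}
Let $G=P\Gamma_n/\Gamma$. Since $\Gamma\to\pi_1(X_\Gamma)$ is onto, $\Pi(X_\Gamma,G)$ is a quotient of $P\Gamma_n$. It is generated by the images of the finitely many reflections of Corollary \ref{gen}. So we only need a good point on the image of each of their mirrors.

Let $Y\simeq\B^{n-1}$ be one of these mirrors, and let $\Omega|_Y$ be the space of pull-backs to $Y$ of the forms in $\Omega$. It is nonzero by Lemma \ref{imm}, and it is preserved by a dense subgroup of $SU(n-1,1)$. If its dimension were less than $n$, it would be a representation of $SU(n-1,1)$, necessarily trivial. But $Y$ has no nonzero invariant $1$-form. Therefore $\dim\Omega_\Gamma|_Y\geq n$ for small $\Gamma$.

This means that the image of $Y$ in $\Alb(X_\Gamma)$ lies in no translate of an abelian subvariety of dimension at most $n-1$. Now $\alpha(\Delta)$ is a finite union of such translates. Hence the Albanese fiber through the image of a general point of $Y$ misses $\Delta$, and that point is good by Lemma \ref{imm}.
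\end{proof}

The boundary is made negligible by ramifying along it, as in \cite{Hi} and \cite{U}.

\begin{prop} \label{cusp}
Let $\Gamma$ be a level. For a prime $p$, let $X_p$ be the toroidal compactification of level $\Gamma\cap\Gamma_n(p)$. Then $K_{X_p}$ is ample for large $p$, and the Chern ratios of $X_p$ tend to those of $\P^n$.
\end{prop}

\begin{proof}
Let $\rho\in L_n$ be a primitive isotropic vector. The center of the unipotent stabilizer of $\rho$ in $\Gamma_n$ consists of the maps $x\mapsto x+t\sqrt{-7}\langle x,\rho\rangle\rho$ with $t\in\Z$. Such a map is in $\Gamma_n(p)$ exactly when $p$ divides $t$. So, if $p$ does not divide $[\Gamma_n:\Gamma]$, the finite map $f:X_p\to X_\Gamma$ has ramification index $p$ along the whole boundary $\Delta_p$, and it is \'etale elsewhere. Thus $\Delta_p=\frac1pf^*\Delta$, and log Chern classes are preserved by $f^*$. Since $\Delta_p$ is nonsingular, the residue sequence gives
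$$K_{X_p}=f^*\Big((n+1)\L-\frac1p\Delta\Big), \ \ \ \ c(X_p)=f^*\Big(\bar c(X_\Gamma,\Delta)\cdot\big(1+\frac1p\Delta\big)\Big).$$
The class $\L-\epsilon\Delta$ is ample for small $\epsilon>0$, which proves the first assertion. The second follows from \eqref{HM}.
\end{proof}

\begin{thm} \label{main}
Let $n\geq 2$, and let $T$ be a nonsingular projective variety. There are nonsingular projective $n$-folds $V$ with $K_V$ ample and $\pi_1(V)\simeq\pi_1(T)$ such that, for all partitions $I$ of $n$ at once,
$$\frac{c_I(V)}{c_1^n(V)} \ \ \text{is arbitrarily close to} \ \ \frac{c_I(\P^n)}{(n+1)^n}.$$
In particular, $\sigma(V)$ is arbitrarily close to $2+\frac2n$. Given $\ell>0$, we may also require that $V$ has a big and base point free divisor $H$ with $K_V-\ell H$ ample.
\end{thm}

\begin{proof}
Take $\Gamma$ small and then $p$ large. By Propositions \ref{ballrefl} and \ref{cusp}, the variety $X_p$ is reflective, and its Chern ratios are as close as we wish to those of $\P^n$. We apply Theorem \ref{transfer} to $X_p$.
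\end{proof}

\begin{rmk}
Normalize the K\"ahler-Einstein metric of $V$ by $\mathrm{Ric}=-\omega$. In Yau's proof of the inequality, $\frac1{\sigma(V)}-\frac n{2n+2}$ is a dimensional constant times the mean square of the difference between the curvature of $V$ and that of the ball. So simply connected K\"ahler-Einstein manifolds can be arbitrarily close to complex hyperbolic in this averaged sense.
\end{rmk}

\begin{rmk}
By Example \ref{prod}, the same proof approximates the Chern ratios of $\P^{n_1}\times\cdots\times\P^{n_r}$ for any partition of $n$. These are the ratios of the compact quotients of $\B^{n_1}\times\cdots\times\B^{n_r}$.
\end{rmk}

\section{Density of Chern slopes.} \label{s7}

\begin{thm} \label{dense}
Let $n\geq2$, and let $T$ be a nonsingular projective variety. The Chern slopes of nonsingular projective $n$-folds with ample canonical class and fundamental group $\pi_1(T)$ are dense in $[\frac12,2+\frac2n]$.
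\end{thm}

\begin{proof}
Fix $t$ with $\frac n{2n+2}<t<2$, and an integer $\ell\geq1$. Take $V$ and $H$ as in Theorem \ref{main}, with $1/\sigma(V)<t$. For $j\geq1$, let $Y_j$ be the double cover of $V$ given by $y^2=w$ in the total space of $\O_V(jH)$, where $w$ is a general section of $\O_V(2jH)$.

The section $y^2$ and the sections of $\O_V(2jH)$ define a generically finite morphism on this total space, with fibers of dimension at most $n-1$. The variety $Y_j$ is the preimage of a general hyperplane. By Theorem \ref{GM}, we have $\pi_1(Y_j)\simeq\pi_1(V)$.

The total Chern class of $Y_j$ is the pull-back of $c(V)(1+jH)(1+2jH)^{-1}$. So its canonical class is the pull-back of the ample class $K_j:=K_V+jH$, and
$$\mu_j:=\frac1{\sigma(Y_j)}=\frac{\big(c_2(V)+jK_VH+2j^2H^2\big)\cdot K_j^{n-2}}{K_j^n}.$$
The same formula gives $\mu_0=1/\sigma(V)<t$. Since $H^n>0$, the numbers $\mu_j$ tend to $2$.

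We now bound their increments. Write $D\leq D'$ when $D'-D$ is nef. Then
$$H\leq\tfrac1\ell K_j, \ \ \ \ K_j\leq K_{j+1}\leq\big(1+\tfrac1\ell\big)K_j, \ \ \ \ K_V+(4j+2)H\leq4K_j.$$
From $j$ to $j+1$, the first factor of the numerator grows by $H\cdot(K_V+(4j+2)H)$. By Miyaoka \cite{Mi}, the class $c_2(V)$ is nonnegative on any product of $n-2$ nef classes, because $K_V$ is nef. Therefore
$$\mu_{j+1}\leq\big(1+\tfrac1\ell\big)^{n-2}\big(\mu_j+\tfrac4\ell\big).$$
The first $j$ with $\mu_j\geq t$ then satisfies $\mu_j\leq(1+\frac1\ell)^{n-2}(t+\frac4\ell)$. As $\ell$ was arbitrary, $1/t$ is a limit of slopes.
\end{proof}

\begin{rmk}
The upper end of the interval is optimal. For $n=2$ and general $T$, Reid's conjecture predicts that the lower end is optimal too (see \cite{FL}). We make no such claim for $n\geq3$.
\end{rmk}

\section{Appendix: Hermitian lattices over $\Q(\sqrt{-7})$.} \label{ap}

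Here we collect the arithmetic used in Section \ref{s5}. It rests on strong approximation for special unitary groups \cite[Thm. 7.12]{PR} and on two known covolumes.

\begin{lem} \label{roots}
Let $L$ be a nondegenerate lattice which is not negative definite. Assume that its Gram matrix has rank at least $2$ modulo every prime ideal of $\O$. Then $L[\frac12]$ contains a root. If $L$ is indefinite, then $L$ contains a root.
\end{lem}

\begin{proof}
First, each $L\otimes\Z_p$ contains a root. If $p\neq7$, then $p$ is unramified, so some vector has unit norm, and every unit of $\Z_p$ is a norm from $\O\otimes\Z_p$. If $p=7$, the form reduces to a quadratic form of rank at least $2$ over $\F_7$. This represents $1$, and a $7$-adic unit congruent to $1$ is a square.

By the Hasse-Minkowski theorem, $L\otimes\Q$ has a root $v$. As the rank is at least $2$, the group $SU(L\otimes\Q_p)$ is transitive on the roots of $L\otimes\Q_p$. Hence the finite adelic points $g$ of $SU$ with $g_pv\in L\otimes\Z_p$ for all $p$ form a nonempty open set. The group $SU$ is noncompact at $2$, where it is a special linear group. If $L$ is indefinite, it is also noncompact at infinity. Strong approximation gives both assertions.
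\end{proof}

\begin{cor} \label{unimod}
Every unimodular lattice of signature $(n,1)$ is isomorphic to $L_n$. For $n\geq1$, the group $\Gamma_n$ is transitive on roots and maps onto $GL(L_n/\tau L_n)$. So every nonzero vector of $L_n/\tau L_n$ is the class of a root. The same holds for $\bar\tau$, and every sublattice of index $2$ contains a root.
\end{cor}

\begin{proof}
We split off roots by Lemma \ref{roots}. This gives the first assertion and the transitivity. The surjectivity follows from strong approximation, since $SU(L_n\otimes\Z_2)=SL_{n+1}(\Z_2)$. A sublattice of index $2$ is the preimage of a hyperplane of $L_n/\tau L_n$ or of $L_n/\bar\tau L_n$.
\end{proof}

The orbifold Euler numbers in dimensions one and two are
$$e(\B^1/P\Gamma_1)=-\frac23 \ \ \ \ \text{and} \ \ \ \ e(\B^2/P\Gamma_2)=\frac17.$$
For the first, $L_1$ is a hyperbolic plane by Corollary \ref{unimod}. In a hyperbolic basis, $SU(L_1)$ consists of the matrices $\left(\begin{smallmatrix}a&b\sqrt{-7}\\ c\sqrt{-7}&d\end{smallmatrix}\right)$ with $a,b,c,d\in\Z$ and $ad+7bc=1$. This group is conjugate to Hecke's subgroup $\Gamma_0(7)$ of $SL_2(\Z)$, whose quotient has Euler number $-\frac86$, and it has index two in $\Gamma_1$. The second value is Holzapfel's volume formula \cite[Ch. 5A]{Hol}, which reads $\frac{7^{5/2}}{32\pi^3}L(3,\chi_{-7})=-\frac1{16}L(-2,\chi_{-7})=\frac17$.

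\begin{lem} \label{vol}
Let $L\subseteq L_2$ have index at most $2$. On the toroidal compactification of $\B^2/\Gamma_2(4)$, let $D_L$ be the reduced divisor given by the mirrors of the roots of $L$. Then $D_L\cdot\L=\frac72\L^2$ if $L=L_2$, and $D_L\cdot\L=\frac32\L^2$ otherwise.
\end{lem}

\begin{proof}
Put $d_n=[P\Gamma_n:\Gamma_n(4)]$. By \eqref{HM}, we have $3\L^2=\bar c_2=\frac{d_2}7$. Each mirror curve is a copy of $\B^1/\Gamma_1(4)$, so its degree with respect to $\L$ is $\frac12\cdot\frac23d_1=\frac{d_1}3$. The group $\Gamma_2$ permutes the mirrors of roots transitively, with stabilizer $\Gamma_1\times\{\pm1\}$. Hence there are $\frac{d_2}{2d_1}$ mirror curves, and
$$D_{L_2}\cdot\L=\frac{d_2}6=\frac72\L^2.$$
By Corollary \ref{unimod}, these curves are equally distributed among the seven nonzero vectors of $L_2/\tau L_2$, and likewise for $\bar\tau$. A hyperplane contains three of the seven vectors, which gives the second value.
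\end{proof}

\end{document}
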